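\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gt}{\widetilde{G}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\title{Slow growth of small generating sets in simple groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a set of non-abelian finite simple groups consists of quotients of a single group of subexponential growth if and only if it has finitely many members of each rank. In that case its Cartesian product is the profinite completion of a group of subexponential growth. We also show that every classical simple group $G$ of rank $r$ has a Cayley graph of bounded degree and diameter $\gg r^{\delta}\log|G|$. For $\SL_n(\Z/p\Z)$ we give five generators with diameter $\gg n^{2.3}\log p$.
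\end{abstract}
\maketitle

Generating sets of $\SL_n(\Z/p\Z)$ grow rapidly when $n$ is fixed. Helfgott \cite{H} proved this for $n=2$, and Gill and Helfgott \cite{GH} proved it for small sets and any $n$. Breuillard, Green and Tao \cite{BGT} and Pyber and Szab\'o \cite{PS} then treated all simple groups of Lie type of bounded rank. The constants in all these results depend on the rank. Here we show that, once the rank is allowed to vary, a bounded set of generators can grow subexponentially in a whole family of simple groups at once. We determine exactly the families for which this happens.

The \emph{rank} of $\Alt(n)$ is $n$, that of a group of Lie type is its Lie rank, and that of a sporadic group is $0$.

\begin{main}
Let $\F$ be a set of pairwise non-isomorphic non-abelian finite simple groups. The following are equivalent.
\begin{enumerate}
\item[(a)] For each $r$, only finitely many members of $\F$ have rank at most $r$.
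\item[(b)] Some finitely generated group of subexponential growth maps onto every member of $\F$.
\item[(c)] $\prod_{G\in\F}G$ is the profinite completion of a finitely generated residually finite group of subexponential growth.
\end{enumerate}
If {\rm (a)} holds, then {\rm (c)} also holds for $\prod_{G\in \F} G^{f(G)}$, for any positive integers $f(G)$ with $\log f(G)=o(\log|G|)$. If $\F$ consists of alternating groups, this condition on $f$ is necessary.
\end{main}

When $\F$ is infinite, these groups have intermediate growth, by Gromov's theorem. For instance, one group of intermediate growth maps onto $\PSL_n(\Z/p\Z)$ for all $n\geq 3$ and all primes $p\leq 2^{2^n}$. The proof is quantitative.

\begin{thmA}
There are absolute constants $d,\delta>0$ such that the following hold.
\begin{enumerate}
\item Every alternating or classical simple group $G$ of rank $r$ has a generating set $A$ with $|A|\leq d$ and $\diam(G,A)\gg r^{\delta}\log |G|$.
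\item For every prime power $q$, the product of all simple alternating groups and all simple groups of Lie type over $\mathbb{F}_q$ is the profinite completion of a group of growth at most $\exp(O_q(t^{1-\delta}))$.
\end{enumerate}
\end{thmA}

For $\SL_n$ we can be explicit. Let $\eta=0.8105\ldots$ be the real root of $\eta^3+\eta^2+\eta=2$, and put $\beta=\log_2(1/\eta)=0.303\ldots$.

\begin{thmB}
For every $n\geq 5$ there is a set $A$ of five generators of $\SL_n(\Z)$ whose ball of radius $t$ has at most $\exp\big(O((n+tn^{-\beta})\log n)\big)$ elements. For every $k\geq 2$,
\[\diam(\SL_n(\Z/k\Z),A)\gg \frac{n^{2+\beta}\log k}{\log n}.\]
\end{thmB}

By contrast, the standard pair of generators has diameter $O(n^2\log k)$ \cite{KR}. Babai's conjecture \cite{BS} predicts that $\diam(G,A)\leq(\log|G|)^C$ for all non-abelian finite simple groups. We do not prove it. Theorem B shows that, for groups of Lie type, it needs $C>1.15$ even when $|A|\leq5$.

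The closest precedent for the Main Theorem is due to Kassabov and Nikolov \cite{KN}. They showed that a topologically finitely generated product of simple groups of ranks tending to infinity is the profinite completion of a finitely generated group; their theorem does not control growth. Amenable dense subgroups of products of simple groups go back to Lubotzky and Weiss \cite{LW}; see Kionke and Schesler \cite{KS} for recent constructions. Sauer and Schesler \cite{SS} proved that the infimal growth rates of some families, among them elementary matrix groups along a sequence of dimensions, tend to $1$. Theorem B gives a polynomial rate of decay in every dimension.

Our approach is to choose generators of each simple group that satisfy all the short relations of one slowly growing group $L$. This way of bounding growth is used by Kassabov and Pak \cite{KP} and in \cite{SS}. The group $L$ is a permutational extension, in the manner of Bartholdi and Erschler \cite{BE}, of Nekrashevych's simple group \cite{N}. The work lies in making one $L$ serve every alternating and classical group, in every dimension and over every field, while leaving no extra finite quotients. To do so we cut the natural module into many pieces of two kinds, and let Nekrashevych's group move the pieces along a long cycle. Linear maps are applied at one place on the cycle, and the pieces are regrouped at another place far away.

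\section{Notation and background}

\subsection{Growth}
For a subset $A$ of a group, $A_t$ is the set of products of at most $t$ elements of $A\cup A^{-1}$. If $A$ generates $G$, then $\diam(G,A)$ is the least $t$ with $A_t=G$. A group with a finite generating set $A$ has \emph{subexponential growth} if $\log|A_t|=o(t)$. This property passes to quotients and to finitely generated subgroups. We shall use the inequality $|A_t|\leq |A_R|^{1+t/R}$.

Groups act on the right, and $x^h=h^{-1}xh$. The constants implied by $\ll$ and $O(\cdot)$ are absolute unless a subscript says otherwise. For a set $\Omega$, $\Alt(\Omega)$ is the group of finitely supported even permutations of $\Omega$.

\subsection{Finite simple groups}
We use the classification of finite simple groups. Thus a simple group $G$ of large rank is the simple quotient of a group $\Gt$ equal to one of
\[\Alt(V),\quad \SL(V),\quad \SU(V),\quad \Sp(V),\quad \Omega(V).\]
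Here $V$ is a set of size $n$ or a space of dimension $n$, and $n=n(G)$ is comparable to the rank. In the orthogonal case $n$ is even if the characteristic is $2$. In each case $\Gt$ is the derived subgroup of the full group of permutations, linear automorphisms or isometries of $V$.

\begin{prop}[\cite{MT}]\label{p:powers}
If $S$ is a non-abelian finite simple group and $f\leq\sqrt{|S|}$, then $S^f$ is generated by two elements.
\end{prop}

The same then holds for every perfect central extension of $S^f$.

\subsection{A simple group of intermediate growth}\label{s:nek}
We use Nekrashevych's golden mean group, which is described in the last section of \cite{N}. The growth bound in (N4) is \cite[Thm.~3.1]{BNZ}.

There is a Cantor set with a minimal action of the infinite dihedral group $\langle\iota_0,\iota_1\rangle$, and a point $\xi$ fixed by the involution $\iota_0$. There are finite groups $\Phi_0,\Phi_1$ of homeomorphisms such that the $\Phi_k$-orbit of each point $\zeta$ is $\{\zeta,\zeta\iota_k\}$. Put $N=\langle\Phi_0,\Phi_1\rangle$. A point is \emph{regular} if every element of $N$ that fixes it fixes a neighbourhood of it. Regular points are dense.

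A \emph{link} is a pair $\{\zeta,\zeta\iota_k\}$ of distinct points. Its \emph{label} is the non-trivial homomorphism $\chi:\Phi_k\to\Z/2\Z$ that records which elements exchange the two points. By continuity, labels are locally constant. Each $N$-orbit is a chain of labelled links, and the following hold.

\begin{enumerate}
\item[(N1)] The orbit of a regular point is a two-sided infinite chain. The orbit of $\xi$ is a ray with endpoint $\xi$.
\item[(N2)] For every $h\in\Phi_0$, the interior of the fixed set of $h$ accumulates at $\xi$.
\item[(N3)] A segment of length $m\geq1$ in a regular orbit has a labelled copy, possibly reversed, within distance $O(m)$ of any point of any orbit.
\item[(N4)] $N$ has an infinite simple subgroup $H$ of finite index. The growth of $N$ is at most $\exp(O(t^{\alpha_0}))$ for some $\alpha_0<1$.
\end{enumerate}

Fix a regular point $\rho$, and let $X=\rho H$, an infinite set. The preimage of $H$ in the free group on $\Phi_0\cup\Phi_1$ has finite index; fix a finite set $T$ of generators of this preimage. We write $F(T)$ for the free group on $T$, and $D_R$ for the set of points $\rho w$ with $w\in F(T)$ of length at most $R$. Note that $|D_R|\ll R$ for $R\ge1$.

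\section{Inverted orbits and finite models}

\subsection{Inverted orbits}
The \emph{inverted orbit} of a word $w=s_1\cdots s_t$ is
\[O(w)=\{\rho s_{i+1}\cdots s_t: 0\leq i\leq t\}.\]
The next lemma is essentially contained in \cite{N} and \cite[\S3]{BNZ}. We give the argument in the form we need.

\begin{lem}\label{l:inverted}
There is $\alpha_1<1$ such that $|O(w)|\ll t^{\alpha_1}$ for every word $w$ of length $t\geq1$ in $\Phi_0\cup\Phi_1$, and hence for every word of length $t$ in $T^{\pm1}$.
\end{lem}

\begin{proof}
A \emph{trajectory} is a sequence $x,xs_1,xs_1s_2,\dots$; it is determined by its position at any one time. Let $D$ be a segment with one end chosen as the entrance. A \emph{crossing} of $D$ is an interval of time during which a trajectory passes from the entrance to the other end, staying in the interior in between. The number $c(D)$ of crossings depends only on the labels of $D$.

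Number the points of the orbit of $\xi$ as $0=\xi,1,2,\dots$. Let $D_{\chi,m}$ be the symmetric segment made of two copies of $[0,m]$, whose ends $0$ are joined by a $\Phi_0$-link with label $\chi$. Let $\mathcal{C}$ be the set of those $\chi$ for which $D_{\chi,m}$ occurs in a regular orbit for every $m$.

Every $h\in\Phi_0$ is killed by some $\chi\in\mathcal{C}$. Indeed, by (N2) there are regular points $\zeta_i\to\xi$ fixed by $h$. We may assume that their $\Phi_0$-links all have the same label $\chi$, and then $\chi(h)=0$. Both $\zeta_i$ and $\zeta_i\iota_0$ tend to $\xi$, and labels are locally constant, so $\chi\in\mathcal{C}$.

An \emph{excursion} of level $m$ is an interval of time during which a trajectory in the ray goes from $m$ down to $0$ and back to $m$, staying below $m$ in between. Let $e_m\leq t$ be the number of these. To an excursion assign the product $h$ of the letters from $\Phi_0$ that are applied while it is at $0$. Folding $D_{\chi,m}$ onto $[0,m]$ identifies its crossings with the excursions for which $\chi(h)=1$. Hence
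\[c(D_{\chi,m})\leq e_m,\qquad \sum_{\chi\in\mathcal{C}}c(D_{\chi,m})\leq(|\mathcal{C}|-1)e_m.\]

By (N3) there is an integer $K\geq2$ such that every segment of length $Km$ in any orbit contains a copy of $D_{\chi,m}$, for each $\chi\in\mathcal{C}$. Fix such a copy in $[0,Km]$. Each excursion of level $Km$ crosses it on the way down, and the crossing determines the excursion. So $e_{Km}\leq c(D_{\chi,m})$ for each $\chi\in\mathcal{C}$. Averaging over $\chi$ gives
\[e_{Km}\leq(1-1/|\mathcal{C}|)\,e_m.\]
Thus $e_m\ll tm^{-\theta}$ for some $\theta>0$, when $m$ is a power of $K$.

Now $|O(w)|$ is the number of trajectories that pass through $\rho$. At most $2Km+1$ of them start within distance $Km$ of $\rho$. Each of the others crosses one of two fixed copies of $D_{\chi,m}$, one on each side of $\rho$. Hence $|O(w)|\leq 2Km+1+2e_m$. Take $m$ to be a power of $K$ of order $\sqrt t$.
\end{proof}

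\subsection{Finite models}

\begin{lem}\label{l:model}
For every integer $R\geq1$ there is a set $Y=Y_R$ with $2\leq|Y|\ll R$ and a transitive action of $F(T)$, together with injections $\nu,\phi:D_R\to Y$ with disjoint images, such that for all $w\in F(T)$ of length at most $R$:
\begin{enumerate}
\item if $w$ is trivial in $H$, then it acts trivially on $Y$;
\item $\nu(\rho w)=\nu(\rho)w$ and $\phi(\rho w)=\phi(\rho)w$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $j=[N:H]$, and let $\ell$ bound the lengths of the elements of $T$ as words in $\Phi_0\cup\Phi_1$. Let $\Sigma$ be the segment of radius $\ell R+1$ about $\rho$. By (N3), some segment of length $O(R)$ in $\rho N$ contains $2j+5$ disjoint copies of $\Sigma$. Number them in order. Two of the copies numbered $1$, $j+3$, $2j+5$ have the same orientation. Identify these two and discard what lies beyond them.

This gives a labelled cycle of length $O(R)$ that contains $j+1$ disjoint copies of $\Sigma$. The free group on $\Phi_0\cup\Phi_1$ acts transitively on it. Every ball of radius $\ell R+1$ in the cycle is a copy of a ball in $\rho N$, which gives (1).

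The group $F(T)$ has at most $j$ orbits on the cycle. So two of the copies of $\Sigma$ have their centres in the same orbit $Y$. Let $\nu$ and $\phi$ be the restrictions to $D_R$ of the isomorphisms from $\Sigma$ to these two copies.
\end{proof}

\section{A group that grows slowly}

For any set $Y$, put
\[\Omega_1(Y)=(Y\times\{1,2,3,4\})\sqcup\{*_1\},\qquad \Omega_2(Y)=(Y\times\{1,2\})\sqcup\{*_2\}.\]
Permutations of $Y$ act on these sets through the first coordinate, fixing $*_1$ and $*_2$. Define
\[M(Y)=\Big(\bigoplus_{y\in Y}\Z^2\Big)\times\Alt(\Omega_1(Y))\times\Alt(\Omega_2(Y)),\qquad L=M(X)\rtimes H.\]

The group $M(\{\rho\})\cong\Z^2\times\Alt(5)\times\Alt(3)$ is a subgroup of $L$. Let $g_1,g_2$ be the standard basis of $\Z^2$, and let $r_1,r_2$ generate $\Alt(5)\times\Alt(3)$. Let $F$ be the free group on $T\cup\{g_1,g_2,r_1,r_2\}$; it maps to $L$ in the evident way. Finally, let
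\[F^0=\langle\, T,\ r_1,\ r_2,\ g_j^{-1}g_j^{s}\ (j=1,2;\ s\in T)\,\rangle\leq F.\]

We use two simple remarks. First, $3$-cycles whose supports form a connected hypergraph on a set generate the alternating group of that set. So, for a group acting transitively on $Y$ and any $y\in Y$,
\begin{equation}\label{e:alt}
\text{the conjugates of $\Alt(\Omega_k(\{y\}))$ generate $\Alt(\Omega_k(Y))$.}
\end{equation}
Second, let $w=z_1\cdots z_t$ be a word in the generators of $F$ and their inverses. Let $h_i\in F(T)$ be the product of the letters from $T^{\pm1}$ among $z_{i+1},\dots,z_t$. Then
\begin{equation}\label{e:collect}
w=h_0\prod_{i:\ z_i\notin T^{\pm1}}z_i^{h_i},
\end{equation}
and the image of $z_i^{h_i}$ in $L$ lies in $M(\{\rho h_i\})$.

\begin{prop}\label{p:L}
There is $\alpha<1$ such that, for $t\ge1$, the words of length at most $t$ in $F$ take at most $\exp(O(t^\alpha))$ values in $L$. The image $L^0$ of $F^0$ in $L$ has no non-trivial finite quotient.
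\end{prop}

\begin{proof}
In \eqref{e:collect} there are $\exp(O(t^{\alpha_0}))$ possibilities for the image of $h_0$, by (N4). By Lemma \ref{l:inverted}, the rest of the product lies in $M(O)$ for some $O\subset D_t$ with $|O|\ll t^{\alpha_1}$. It is determined by $O$, by $2|O|$ integers of absolute value at most $t$, and by two permutations of at most $4|O|+1$ points. This leaves $\exp(O(t^{\alpha_1}\log 2t))$ possibilities. So any $\alpha$ with $\max(\alpha_0,\alpha_1)<\alpha<1$ will do.

By \eqref{e:alt}, $L^0$ contains $\Alt(\Omega_1(X))$ and $\Alt(\Omega_2(X))$. These groups and $H$ are infinite and simple, so they have trivial image in any finite quotient $Q$ of $L^0$. For $h,h'\in H$,
\[g_j^{-1}g_j^{hh'}=(g_j^{-1}g_j^{h})^{h'}\,(g_j^{-1}g_j^{h'}).\]
Hence all the elements $g_j^{-1}g_j^h$ lie in $L^0$, and $h\mapsto g_j^{-1}g_j^h$ induces a homomorphism $H\to Q$. This homomorphism is trivial. So every generator of $L^0$ has trivial image in $Q$.
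\end{proof}

\section{Moving from $L$ to finite simple groups}

The following is the main step.

\begin{prop}\label{p:key}
There is an absolute constant $C_0$ with the following property. Let $G$ be an alternating or classical simple group, and let $f,R\geq1$ be integers with
\begin{equation}\label{e:admissible}
n(G)\geq C_0R^2,\qquad \log f\leq\frac{\log|G|}{C_0R^2}.
\end{equation}
Then there is a homomorphism $\pi:F\to G^f$ such that $\pi(F^0)=G^f$, and such that $\pi(w)=1$ for every word $w$ of length at most $R$ that is trivial in $L$.
\end{prop}

Note that there is no condition on the field. Throughout this section $Y=Y_R$ is given by Lemma \ref{l:model}, and $n=n(G)$.

\subsection{Cutting up the natural module}
Put $n_1=|\Omega_1(Y)|=4|Y|+1$ and $n_2=|\Omega_2(Y)|=2|Y|+1$. The integers $2n_1$ and $n_2$ are coprime. So, for $C_0$ large, we can write
\[n=n_1a_1+n_2a_2,\qquad a_1\text{ even},\quad a_1,a_2\geq12.\]
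Then $a_2\equiv n \pmod 2$. We claim that there is a decomposition
\begin{equation}\label{e:slots}
V\cong V_1^{\,n_1}\oplus V_2^{\,n_2},\qquad \dim V_k=a_k.
\end{equation}
If $V$ carries a form, the sum is to be orthogonal. In the alternating case it is a disjoint union, and dimension means size.

Only the orthogonal case needs comment. Take $V_1$ to be split. The Witt group of quadratic forms over a finite field has exponent dividing $4$, and $n_2$ is odd. So there is a Witt class whose $n_2$-th multiple is the class of $V$. The forms in this class have dimension of the same parity as $n$, and we take $V_2$ to be the one of dimension $a_2$. The two sides of \eqref{e:slots} then have the same class and the same dimension, so they are isometric.

Call the summands in \eqref{e:slots} \emph{slots}, and index the slots of type $k$ by $\Omega_k(Y)$. The group
\[P=\Alt(\Omega_1(Y))\times\Alt(\Omega_2(Y))\]
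acts on $V$ by permuting slots. It is perfect, so it lies in $\Gt$.

A \emph{triple} is an ordered pair of distinct slots of type $1$, together with a slot of type $2$. Let $J$ be the group of the same kind as $\Gt$ on $V_1\oplus V_1\oplus V_2$; it is quasisimple. Each triple $\tau$ gives an embedding $x\mapsto x_\tau$ of $J$ in $\Gt$, acting trivially on the other slots. We have $(x_\tau)^p=x_{\tau p}$ for $p\in P$. Elements supported on disjoint sets of slots commute.

\begin{lem}\label{l:generate}
The subgroups $J_\tau$ generate $\Gt$.
\end{lem}

\begin{proof}
Fix a slot $W$ of type $1$. Any slot lies in a triple together with $W$. In the alternating case, the $3$-cycles through two fixed points of $W$ generate $\Gt$. In the linear case, take a basis adapted to the slots. The elementary matrices in the row and the column of one basis vector in $W$ generate $\Gt$. Each of these generators lies in some $J_\tau$.

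Otherwise choose a hyperbolic pair $e,e'$ in $W$. Let $U$ and $U'$ be the unipotent radicals of the stabilisers of $\langle e\rangle$ and $\langle e'\rangle$. These are opposite parabolic subgroups, so $\langle U,U'\rangle$ is normal in $\Gt$, and hence equals $\Gt$.

For $u\in U$, let $v(u)$ be the component of $e'u$ in $\langle e,e'\rangle^\perp$. The map $v$ is a homomorphism from $U$ onto the additive group $\langle e,e'\rangle^\perp$, and $u$ fixes every vector orthogonal to $e$, $e'$ and $v(u)$. Now $\langle e,e'\rangle^\perp$ is the sum of its intersections with the slots. So $U$ is generated by those $u$ for which $v(u)$ lies in a single slot. Such a $u$ is supported on a triple $\tau$ containing $W$, and it lies in the corresponding unipotent radical of $J_\tau$. The same applies to $U'$.
\end{proof}

\subsection{The generators}

\begin{proof}[Proof of Proposition \ref{p:key}]
It is enough to construct $\pi$ with values in $\Gt^f$. We embed $P$ diagonally in $\Gt^f$, and extend $x\mapsto x_\tau$ to $J^f$ coordinatewise.

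Let $S$ be the simple quotient of $J$. Since $a_1+a_2\geq n/n_1\gg n/R$, the order formulas give $\log|S|\gg R^{-2}\log|G|$. For $C_0$ large, \eqref{e:admissible} then gives $f\leq\sqrt{|S|}$. By Proposition \ref{p:powers}, $J^f$ is generated by two elements $x_1,x_2$.

For $y\in Y$, define two triples, listing the slots of type $1$ first:
\[\tau_1(y)=\big((y,1),(y,2);(y,1)\big),\qquad \tau_2(y)=\big((y,3),(y,4);(y,2)\big).\]
These $2|Y|$ triples are pairwise disjoint, and none contains $*_1$ or $*_2$. Define $\pi$ as follows.
\begin{itemize}
\item For $s\in T$, $\pi(s)$ permutes the slots through the action of $s$ on $Y$. It lies in $P$, because each $\Omega_k(Y)$ contains an even number of copies of $Y$.
\item $\pi(r_i)\in P$ is the permutation $r_i$, with $\rho$ replaced by $\phi(\rho)$.
\item $\pi(g_j)=(x_j)_{\tau_j(\nu(\rho))}$.
\end{itemize}

We first show that $\pi(F^0)=\Gt^f$. By \eqref{e:alt}, $\pi(F^0)$ contains $P$. Some $s\in T$ moves $\nu(\rho)$. So $\pi(F^0)$ contains $(x_j)_\tau^{-1}(x_j)_{\tau'}$ for one pair of disjoint triples $\tau,\tau'$. As $n_1\geq9$ and $n_2\geq5$, the group $P$ is transitive on such pairs, so the same holds for every pair. Given $\tau$, choose $\tau',\tau''$ so that the three triples are disjoint. Then $\pi(F^0)$ contains
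\[\big\langle (x_1)_\tau(x_1)_{\tau'}^{-1},\ (x_2)_\tau(x_2)_{\tau''}^{-1}\big\rangle.\]
This group induces the perfect group $J^f$ on $\tau$, and cyclic groups on $\tau'$ and $\tau''$. Its derived subgroup is therefore $(J^f)_\tau$. Lemma \ref{l:generate}, applied in each coordinate, gives $\pi(F^0)=\Gt^f$.

Next, define $\psi:M(D_R)\to\Gt^f$ as follows. It sends the $j$-th basis vector at $y\in D_R$ to $(x_j)_{\tau_j(\nu(y))}$, and it transports the two alternating factors by means of $\phi$. Since $\nu$ and $\phi$ are injective with disjoint images, the elements that have to commute are supported on disjoint sets of slots. So $\psi$ is a homomorphism.

Let $w$ be a word of length at most $R$ that is trivial in $L$, and write it as in \eqref{e:collect}. Then $h_0$ is trivial in $H$, so $\pi(h_0)=1$ by Lemma \ref{l:model}(1). Also, the product of the elements $z_i^{h_i}$ is trivial in $M(D_R)$. By Lemma \ref{l:model}(2), $\psi$ sends each of these elements to $\pi(z_i^{h_i})$. Hence $\pi(w)=1$.
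\end{proof}

\section{Groups with prescribed simple quotients}

We begin with the two necessary conditions. Both follow from standard arguments.

\begin{lem}\label{l:necessary}
Let $\Gamma$ be a finitely generated group of subexponential growth.
\begin{enumerate}
\item For each $r$, $\Gamma$ has only finitely many non-abelian finite simple quotients of rank at most $r$, up to isomorphism.
\item If $\Gamma$ maps onto $\Alt(n)^{f(n)}$, with $f(n)\ge1$, for infinitely many $n$, then $\log f(n)=o(n\log n)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise there are simple quotients $G_i\leq\GL_m(K_i)$ with $|G_i|\to\infty$, where $m$ is fixed and the fields $K_i$ are algebraically closed. Let $K$ be a non-principal ultraproduct of the $K_i$. By the Tits alternative \cite{T}, the image of $\Gamma$ in $\GL_m(K)$ is virtually solvable. By the Lie--Kolchin--Mal'cev theorem, some subgroup $\Gamma_0$ of finite index has triangularisable image. As $\Gamma_0$ is finitely generated, \L o\'s's theorem shows that its image in $G_i$ is solvable for infinitely many $i$. For these $i$ we get $|G_i|\leq[\Gamma:\Gamma_0]!$, a contradiction.

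(2) Let $A=A^{-1}$ be a finite generating set. Given $\epsilon>0$, choose $R$ with $|A_R|<(1+\epsilon)^R$. Consider an action of $\Gamma$ on $n$ points. In any induced subgraph of its Schreier graph, each point is the centre of a ball of radius less than $R$ that grows by a factor of at most $1+\epsilon$ when its radius is increased by $1$. Remove such balls one after another. This divides the points into parts of size at most $|A_R|$, in such a way that $xs$ lies outside the part of $x$ for at most $2\epsilon|A|n$ pairs $(x,s)$.

The action is determined by a list of the points part by part, the sizes of the parts, the moves within the parts, and the values of these exceptional $xs$. So there are at most
\[n!\;2^n\,(|A_R|+1)^{|A|n}\,n^{2\epsilon|A|n}\]
actions. On the other hand, there are at least $f(n)\,n!/2$. Since $\epsilon$ is arbitrary, (2) follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
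Clearly (c) implies (b). By Lemma \ref{l:necessary}, (b) implies (a), and the condition on $f$ is necessary for alternating groups. It remains to assume (a) and $\log f(G)=o(\log|G|)$, and to construct a group $\Gamma$.

We may remove finitely many members of $\F$, and restore them at the end as direct factors of $\Gamma$. So assume that every $G\in\F$ is alternating or classical and satisfies \eqref{e:admissible} with $R=1$ and $f=f(G)$. Let $R(G)$ be the largest $R$ for which \eqref{e:admissible} holds. For each $R$, only finitely many $G$ have $R(G)<R$.

Proposition \ref{p:key}, applied with $R=R(G)$, gives homomorphisms $F\to G^{f(G)}$. Together they define a homomorphism
\[F\longrightarrow\prod_{G\in\F}G^{f(G)}.\]
Let $A$ be the image of the set of free generators, and let $\Gamma$ be the image of $F^0$. Then $\Gamma$ is finitely generated and residually finite, and it maps onto each $G^{f(G)}$.

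\emph{Growth.} Fix $R\geq1$. Two words of length at most $R$ that agree in $L$ agree in every factor with $R(G)\geq 2R$. By Proposition \ref{p:L}, the projection of $A_R$ to the product of these factors has at most $\exp(O(R^\alpha))$ elements. The product of the remaining factors is finite. Therefore
\begin{equation}\label{e:growth}
\log|A_t|\leq\sum_{R(G)<2R}f(G)\log|G|+O(R^\alpha+tR^{\alpha-1}).
\end{equation}
Letting first $t$ and then $R$ tend to infinity, we see that $\langle A\rangle$ has subexponential growth. Hence so does $\Gamma$.

\emph{Finite quotients.} For a finite set $\E\subset\F$, write $P_\E=\prod_{G\in\E}G^{f(G)}$. The groups $G^{f(G)}$ have no composition factors in common, so $\Gamma$ projects onto $P_\E$. Regard $P_\E$ also as a subgroup of the full product. Then $K_\E=\Gamma\cap P_\E$ is normal in $P_\E$, so it is a product of some of the simple factors. Let $K$ be the union of the groups $K_\E$.

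A word that is trivial in $L$ is trivial in all but finitely many factors. So $\Gamma/K$ is a quotient of $L^0$, and it has no non-trivial finite quotient, by Proposition \ref{p:L}. It follows that, for any finite quotient $Q$ of $\Gamma$, some $K_\E$ maps onto $Q$. In particular, $Q$ is a direct product of members of $\F$.

Apply this conclusion to the family $\F\setminus\{G\}$. It shows that the projection of $\Gamma$ away from $G^{f(G)}$ does not map onto $G$. By Goursat's lemma, $\Gamma$ contains $G^{f(G)}$. Hence $K_\E=P_\E$ for every $\E$, and $\Gamma=P_\E\times\Gamma_\E$, where $\Gamma_\E$ is the kernel of the projection to $P_\E$.

Now let $Q$ be any finite quotient of $\Gamma$, and choose $\E$ such that $P_\E$ maps onto $Q$. The image of $\Gamma_\E$ is central in $Q$, and $Q$ has trivial centre. So $\Gamma\to Q$ factors through the projection to $P_\E$. Thus the profinite completion of $\Gamma$ is $\prod_{G\in\F}G^{f(G)}$.
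\end{proof}

\begin{proof}[Proof of Theorem A]
Take $f=1$, so that $R(G)$ has order $\sqrt{n(G)}$.

(1) Let $A\subset G$ be the image of the set of free generators of $F$. As in \eqref{e:growth}, we have $\log|A_t|\ll R^\alpha+tR^{\alpha-1}$ with $R=R(G)$. If $n=n(G)$ is large and $A_t=G$, this forces $t\gg n^{(1-\alpha)/2}\log|G|$. For bounded $n$, take any generating pair and use $|A_t|\leq 5^t$.

(2) For this family the sum in \eqref{e:growth} is $O_q(R^6)$. Take $R=\lceil t^{1/7}\rceil$.
\end{proof}

\section{Explicit generators of $\SL_n(\Z/p\Z)$}

For Theorem B we may use the first Grigorchuk group in place of $H$, since extra finite quotients do no harm there.

Its generators $a,b,c,d$ are involutions of $X_m=\{0,1\}^m$, for each $m\geq1$. The generator $a$ changes the first letter. The generators $b,c,d$ fix the first letter, and act on the rest of the string by
\[b=(a,c),\qquad c=(a,d),\qquad d=(1,b),\]
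according as the first letter is $0$ or $1$. The set $\{1,b,c,d\}$ is a group, and $\langle a,b,c\rangle$ is transitive on $X_m$. The two points $\rho_m=1^m$ and $\sigma_m=1^{m-1}0$ are fixed by $b$, $c$ and $d$.

Let $w$ be a word in $a,b,c,d$. For each trajectory of $w$ in $X_m$, list in order its terms that equal $\rho_m$ or $\sigma_m$. A \emph{visit} is a maximal run of terms $\rho_m$ in such a list. Let $v_m(w)$ be the total number of visits. The next bound uses Bartholdi's weights \cite{B}; compare the counts of traverses in \cite[\S4]{BNZ}.

\begin{lem}\label{l:visits}
If $w$ has length $t$, then $v_m(w)\ll\eta^mt+2^m$.
\end{lem}

\begin{proof}
Give $a,b,c,d$ the weights $1-\eta^3$, $\eta^3$, $1-\eta^2$, $1-\eta$, and let $\|w\|$ be the total weight of $w$. Multiply out each maximal block of letters from $\{b,c,d\}$. This does not increase the weight, since $\|b\|=\|c\|+\|d\|$. It does not change $v_m$, since these letters fix $\rho_m$ and $\sigma_m$.

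Let $m\geq2$. For $i\in\{0,1\}$, let $w_i$ be the word obtained by recording, letter by letter, how the new word acts on the tail of a string that begins with $i$. Each letter $x\in\{b,c,d\}$ contributes one of its two components to $w_0$ and the other to $w_1$. The two components have total weight $\eta(\|a\|+\|x\|)$, by the equation for $\eta$. Every such letter, except perhaps the first, is preceded by an $a$. Hence
\[\|w_0\|+\|w_1\|\leq\eta\|w\|+1.\]

We have $\rho_m=1\rho_{m-1}$ and $\sigma_m=1\sigma_{m-1}$. So, up to repetitions, the list for the trajectory of $iy$ under $w$ is a sublist of that for the trajectory of $y$ under $w_i$. Thus
\[v_m(w)\leq v_{m-1}(w_0)+v_{m-1}(w_1).\]
After $m-1$ steps we have $2^{m-1}$ words, of total length $O(\eta^mt+2^m)$. Finally, a word of length $\ell$ has at most $\ell+1$ visits in $X_1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Choose $m\geq1$ with $2^{m+1}<n\leq2^{m+2}$. Index the basis of $\Z^n$ by
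\[(X_m\times\{1,2\})\sqcup\{z_1,\dots,z_j\},\qquad j=n-2^{m+1}\geq1.\]
Let $a,b,c$ act by permutation matrices, which have determinant $1$. Let $r$ be a signed permutation matrix of determinant $1$ that induces the cycle
\[\big((\sigma_m,1),(\sigma_m,2),z_1,\dots,z_j\big)\]
and fixes the other basis vectors. Write $E_{xy}(k)$ for the elementary matrix with entry $k$ in position $(x,y)$. Put $u=E_{(\rho_m,1),(\rho_m,2)}(1)$ and $A=\{a,b,c,r,u\}$.

Conjugating $u$ by $\langle a,b,c,r\rangle$, we obtain an elementary matrix with entry $\pm1$ for each arrow of each of the cycles
\[(x,1)\to(x,2)\to z_1\to\dots\to z_j\to(x,1),\qquad x\in X_m.\]
These arrows form a strongly connected graph on the basis. Taking commutators along paths gives every $E_{xy}(1)$. So $A$ generates $\SL_n(\Z)$.

Let $w$ be a word of length at most $t$ in $A^{\pm1}$. As in \eqref{e:collect}, write $w=h_0\prod_i(u^{\pm1})^{h_i}$, where the $h_i$ are signed permutation matrices. Let $\overline w$ be obtained from $w$ by deleting the letters $r^{\pm1}$ and $u^{\pm1}$. Each letter $u^{\pm1}$ occurs while exactly one trajectory of $\overline w$ is at $\rho_m$, and so it belongs to a visit of $\overline w$.

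During a visit, this trajectory avoids $\sigma_m$. So the two basis vectors that travel with it are not affected by $r$. Consequently $u^{h_i}=u^{h_{i'}}$ when the letters in positions $i$ and $i'$ belong to the same visit. If a letter in a position $i''$ between them belongs to another visit, then the trajectory is away from $\rho_m$ at that time. In that case $u^{h_i}$ and $u^{h_{i''}}$ involve disjoint pairs of basis vectors, and they commute.

We may therefore collect the factors of each visit at the position of the first of them. This gives
\[w=h_0\prod_{\ell=1}^{v}E_{x_\ell y_\ell}(k_\ell),\qquad \sum_\ell|k_\ell|\leq t.\]
By Lemma \ref{l:visits}, and allowing trivial factors, we may take $v=\lceil C(n+tn^{-\beta})\rceil$ for an absolute constant $C\geq1$. Then $t/v\leq n$, and
\[|A_t|\leq 2^n n!\cdot n^{2v}\cdot 2^v\binom{t+v}{v}\leq\exp(O(v\log n)).\]
This is the first assertion.

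The group $\SL_n(\Z/k\Z)$ is a quotient of $\SL_n(\Z)$, and it has at least $k^{n(n-1)/2}$ elements. So its diameter $t$ satisfies
\[n^2\log k\ll(n+tn^{-\beta})\log n.\]
For large $n$ this is the second assertion. For bounded $n$ it follows from $|A_t|\leq 11^t$.
\end{proof}

\section{Generalisations}

The Main Theorem completely describes the products of alternating groups, with multiplicities, that are profinite completions of groups of subexponential growth. For classical groups with multiplicities we have proved only that $\log f(G)=o(\log|G|)$ is sufficient. Necessity would follow if a group of subexponential growth had at most $|G|^{1+o(1)}$ epimorphisms onto a classical group $G$ of large rank. The proof of Lemma \ref{l:necessary}(2) cuts a permutation action into small pieces, and we do not know a substitute for this in a linear representation.

We have not tried to optimise $\delta$ in Theorem A, and we do not know whether the exponent $2+\beta$ in Theorem B is the largest possible for generating sets of bounded size. All our estimates for diameters are lower bounds. They rule out a logarithmic bound that is uniform in the rank, and they are consistent with Babai's conjecture.

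\end{document}
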